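\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\G}{\mathbb G}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\nr}{\mathrm{nr}}\newcommand{\mot}{\mathrm{mot}}
\newcommand{\Griff}{\mathrm{Griff}}\newcommand{\cH}{\mathcal H}\newcommand{\V}{\mathcal V}

\title{On algebraic vector bundles over log uniruled and contractible affine fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In dimension four, Chern classes no longer classify vector bundles over smooth affine varieties. We show that the classification survives on a large class of fourfolds that is defined geometrically. If a stably rational smooth affine complex fourfold is covered by affine lines, then the Chern class map is bijective in every rank. This fails for rational fourfolds of logarithmic Kodaira dimension zero. The proof applies the minimal model program to unramified cohomology. We also answer the generalized Serre question affirmatively for all rationally connected fourfolds with a non-trivial $\G_m$-action and, in rank $2$, for those with a non-trivial action of any connected algebraic group.
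\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth affine complex variety of dimension $d$, and write $\V_r(X)$ for the set of isomorphism classes of rank $r$ algebraic vector bundles on $X$. This paper asks which geometric properties of $X$ force the Chern class map
\begin{equation}\label{chern}
(c_1,\dots,c_r)\colon \V_r(X)\longrightarrow \prod_{i=1}^r\CH^i(X)
\end{equation}
to be a bijection.

For $d\le 3$ no condition is needed, by work that culminated in the theorems of N.~Mohan Kumar and M.~P.~Murthy \cite{MKM} and of A.~Asok and J.~Fasel \cite{AF1}. For $d=4$ and $r=2$, both injectivity and surjectivity can fail. Mohan Kumar found non-trivial stably trivial bundles \cite{MK}. Asok, Fasel and M.~J.~Hopkins found pairs $(c_1,c_2)$ that belong to no bundle \cite{AFH}. Both examples are rational, so the birational type of $X$ does not decide the matter.

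T.~Brazelton, M.~Opie and T.~Syed \cite{BOS} proved that \eqref{chern} is injective for $d=4$ and $r=2$ when $H^5_\mot(X,\Z/2(3))$ and $\CH^3(X)/2$ vanish. They checked this for complements of certain smooth Fano hypersurfaces in $\PP^4$, $\PP^1\times\PP^3$ and $\PP^2\times\PP^2$, and for some cyclic coverings. Their treatment of hypersurface complements uses a smooth irreducible boundary and explicit knowledge of the Chow ring.

We replace the cohomological hypotheses by a condition on the log canonical class. Let $\bar X$ be a smooth projective compactification of $X$ whose boundary $D$ has simple normal crossings. Call $X$ \emph{log uniruled} if $K_{\bar X}+D$ is not pseudo-effective. This holds whenever a general point of $X$ lies on the image of a non-constant morphism $\A^1\to X$ (cf.\ \cite[\S5]{KMc}). Let $\Griff_1(\bar X)$ be the group of homologically trivial $1$-cycles modulo algebraic equivalence. It is a stable birational invariant.

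\begin{theorem}\label{main}
Let $X$ be a log uniruled smooth affine complex fourfold. Suppose that $X$ is stably rational or, more generally, that $\Griff_1(\bar X)=0$. Then \eqref{chern} is bijective for every $r\geq1$, and $\CH^3(X)$ is a $\Q$-vector space.
\end{theorem}

In particular, cancellation holds on $X$ in every rank. Nothing is assumed about the number of boundary components or the way they meet. The hypothesis on $K_{\bar X}+D$ is sharp: Proposition~\ref{sharp} gives a rational fourfold of logarithmic Kodaira dimension $0$ on which $(c_1,c_2)$ is neither injective nor surjective. C.~Voisin asked whether $\Griff_1$ vanishes for every rationally connected variety; see \cite{TZ,TX} for work on this question.

\begin{example}[see Section~\ref{complements}]
Chern classes classify all vector bundles on the complement of any hypersurface of degree at most $4$ in $\PP^4$, however singular or reducible.
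\end{example}

Theorem~\ref{main} rests on an extension theorem for unramified cohomology of top degree.

\begin{theorem}[see Theorem~\ref{dlt}]\label{ext}
Let $X$ be a log uniruled smooth quasi-projective complex fourfold, and let $A=\Z$ or $\Z/m$. Then restriction $H^4_\nr(\bar X,A)\to H^4_\nr(X,A)$ is an isomorphism.
\end{theorem}

We treat a top-degree class as if it were a logarithmic canonical form. Only divisors impose conditions on it, so it survives every step of the minimal model program, and its residues are compatible with adjunction. This reduces Theorem~\ref{ext} to the vanishing theorem of J.-L.~Colliot-Th\'el\`ene and Voisin for uniruled threefolds \cite{CTV}. The strategy is modeled on the use of the minimal model program for dual complexes in \cite{dFKX} and for Witt vector cohomology in \cite{GNT}. The case of one smooth uniruled boundary divisor is in \cite{BOS}.

Our second subject is the generalized Serre question: is every algebraic vector bundle on a topologically contractible smooth affine complex variety trivial \cite[Question~6]{AO}? The answer is yes in dimensions at most $2$. H.~Liu and B.~Roy recently proved it for threefolds with $\CH_0(\bar X)=\Z$ \cite{LR}. This condition holds if $\bar X$ is rationally connected, and Bloch's conjecture predicts it for every contractible $X$. For fourfolds, \cite{BOS,LR,Sy} give conditional criteria and treat particular families. We prove:

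\begin{theorem}\label{serre}
Let $X$ be a smooth affine complex fourfold with the integral homology of a point. Suppose that $\CH_0(\bar X)=\Z$.
\begin{enumerate}
\item If $X$ has a non-trivial $\G_m$-action, then every algebraic vector bundle on $X$ is trivial.
\item Suppose that $X$ has a non-trivial $\G_a$-action or, more generally, satisfies the hypotheses of Theorem~\ref{main}. Then every rank $2$ bundle and every stably trivial bundle on $X$ is trivial. For $r\ge3$, the class $c_3$ identifies $\V_r(X)$ with the $\Q$-vector space $\CH^3(X)$.
\end{enumerate}
In particular, all rank $2$ bundles are trivial as soon as a connected algebraic group acts non-trivially on $X$.
\end{theorem}

This does not settle the generalized Serre question for all fourfolds. In case (2), conservativity of the Betti realization would give $\CH^3(X)=0$, but we do not prove this.

\subsection{Conventions}
\begin{itemize}
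\item Varieties are integral and defined over $\C$. We write $H^i(X,A)$ for the singular cohomology of $X(\C)$, and $H^i_\mot$ for motivic cohomology.
\item $X$ is \emph{acyclic} (resp.\ \emph{$p$-acyclic}) if it has the integral (resp.\ mod $p$) homology of a point.
\item $\cH^q(A)$ is the Zariski sheaf associated with $U\mapsto H^q(U,A)$, and $H^q_\nr(X,A)=H^0(X,\cH^q(A))$.
\item $\bar X$ and $D=\sum D_i$ always denote a compactification and boundary as above.
\item Boundaries of pairs are $\Q$-divisors. The terms klt and dlt are as in \cite{Ko}.
\end{itemize}

\section{Background and tools}

\subsection{Residues}\label{residues}
For a variety $Y$, put $H^q(\C(Y),A)=\varinjlim H^q(U,A)$, where $U$ runs over the non-empty open subsets of $Y$. The niveau spectral sequence for Borel--Moore homology \cite[\S3]{BO} has a row
\begin{equation}\label{kato}
\cdots\to\bigoplus_{\dim Z=a}H^a(\C(Z),A)\xrightarrow{\ \partial\ }\bigoplus_{\dim Z=a-1}H^{a-1}(\C(Z),A)\to\cdots,
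\end{equation}
where $Z$ runs over the closed subvarieties of $Y$. This is a complex, and it is covariant for proper morphisms. If $Z$ is normal and $S\subset Z$ is a prime divisor, the corresponding component of $\partial$ is the usual residue $\partial_S$, up to sign.

For a normal variety $Y$ of dimension $n$ and a reduced divisor $R$ on $Y$, define
\[
\mathcal U(Y,R)=\{u\in H^n(\C(Y),A):\ \partial_Su=0\text{ for all prime divisors }S\not\subset R\}.
\]
If $Y$ is smooth, then $\mathcal U(Y,R)=H^n_\nr(Y\setminus R,A)$ by the Gersten resolution \cite{BO}. If $Y$ is smooth and projective, then $\mathcal U(Y,0)$ depends only on the function field, and we denote it by $H^n_\nr(\C(Y),A)$.

\begin{theorem}[{\cite[Th\'eor\`eme 3.1, Proposition 3.3, Corollaire 6.2]{CTV}}]\label{ctv}
Let $Y$ be a smooth variety of dimension $n\ge1$.
\begin{enumerate}
\item The sheaves $\cH^q(\Z)$ on $Y$ are torsion-free.
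\item If $Y$ is projective and $\CH_0(Y)$ is supported on a proper closed subset, then $H^n_\nr(Y,\Z)=0$ and $H^n_\nr(Y,\Q)=0$. This applies if $Y$ is uniruled or $\CH_0(Y)=\Z$.
\item If $Y$ is projective and uniruled and $n\le3$, then $H^n_\nr(Y,\Z/m)=0$.
\end{enumerate}
\end{theorem}

For $n\le2$, part (3) is the classical vanishing of $H^1(\PP^1)$ and of the Brauer group of a ruled surface.

\subsection{The Bloch--Ogus spectral sequence of a fourfold}
Let $X$ be a smooth fourfold. In the spectral sequence
\[E_2^{p,q}=H^p(X,\cH^q(A))\Rightarrow H^{p+q}(X,A),\]
only terms with $p\le q\le4$ can be non-zero \cite{BO}. Put $A^3(X)=H^3(X,\cH^3(\Z))$. For projective $X$, this is the group of $1$-cycles modulo algebraic equivalence, and the edge map to $H^6(X,\Z)$ is the cycle class map \cite[\S7]{BO}. In general, the Gersten resolution shows that $A^3(X)$ is the quotient of $A^3(\bar X)$ by the classes of curves in $D$. In particular, $\CH^3(X)\to A^3(X)$ is onto with divisible kernel.

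By Theorem~\ref{ctv}(1), multiplication by $m$ on $\cH^4(\Z)$ is injective with cokernel $\cH^4(\Z/m)$. We therefore have an exact sequence
\begin{equation}\label{bockstein}
0\to H^4_\nr(X,\Z)/m\to H^4_\nr(X,\Z/m)\xrightarrow{\ \beta\ }H^1(X,\cH^4(\Z))[m]\to0.
\end{equation}
Set $\delta_X=d_2\circ\beta\colon H^4_\nr(X,\Z/m)\to A^3(X)[m]$. This map commutes with restriction to open subsets. For projective $X$, its image lies in $\Griff_1(X)$.

\begin{lemma}\label{bo}
Let $X$ be a smooth affine fourfold and let $m\ge2$.
\begin{enumerate}
\item The map $\delta_X$ is surjective, with kernel $H^4_\nr(X,\Z)/m$.
\item There are surjections $H^4_\nr(X,\Z/m)\to H^5_\mot(X,\Z/m(3))\to\CH^3(X)[m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ is affine, $H^i(X,A)=0$ for $i\ge5$. The kernel and cokernel of $d_2\colon E_2^{1,4}\to E_2^{3,3}$ are $E_\infty^{1,4}$ and $E_\infty^{3,3}$. This differential is thus bijective, and (1) follows from \eqref{bockstein}.

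For the same reason, $d_2\colon E_2^{0,4}\to E_2^{2,3}$ is onto. The Beilinson--Lichtenbaum theorem \cite{Vo} identifies $H^2(X,\cH^3(\Z/m))$ with $H^5_\mot(X,\Z/m(3))$. This gives the first surjection in (2); for $m=2$ it appears in \cite{BOS}. The second is the motivic Bockstein.
\end{proof}

\subsection{A criterion for bijectivity}
We use the following results on a smooth affine complex fourfold.
\begin{itemize}
\item A class of rank $r\ge4$ in $K_0$ is represented by a vector bundle (Serre), which is unique up to isomorphism \cite{Su}.
\item A bundle of rank $4$ with $c_4=0$, or of rank $3$ with $c_3=0$, has a trivial summand of rank $1$ \cite{Mu,AF2}.
\item Stably isomorphic bundles of rank $3$ are isomorphic \cite{Fa}.
\item $\CH^4$ is uniquely divisible \cite{Sr}.
\end{itemize}

\begin{proposition}\label{criterion}
Let $X$ be a smooth affine fourfold with $H^4_\nr(X,\Z)=0$ and $A^3(X)=0$. Then $\CH^3(X)$ is uniquely divisible, and \eqref{chern} is bijective for every $r$.
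\end{proposition}

\begin{proof}
The group $\CH^3(X)$ is divisible because $A^3(X)=0$. By Lemma~\ref{bo} it is torsion-free, and $H^5_\mot(X,\Z/2(3))=0$.

Let $F^\bullet$ be the filtration of $K_0(X)$ by codimension of support. The natural surjection $\CH^i(X)\to F^i/F^{i+1}$, followed by $c_i$, is multiplication by $(-1)^{i-1}(i-1)!$ \cite[Example 15.3.6]{Fu}. This is bijective for $1\le i\le4$. Hence the total Chern class is a homomorphism from $F^1$ to the multiplicative group $1+\bigoplus_{i\ge1}\CH^i(X)$ that is bijective on graded pieces. It is therefore bijective.

The results listed above now give surjectivity of \eqref{chern} for $r\ge2$ and injectivity for $r\ge3$. Injectivity for $r=2$ is the theorem of \cite{BOS} stated in the introduction. The case $r=1$ is clear.
\end{proof}

\subsection{The minimal model program}
We need four standard facts.
\begin{enumerate}
\item[(M1)] Let $(Y,\Delta)$ be dlt and let $S$ be a component of $\lfloor\Delta\rfloor$. Then $S$ is normal, and $(K_Y+\Delta)|_S\sim_\Q K_S+\Delta_S$ with $(S,\Delta_S)$ dlt. A prime divisor of $S$ that lies in another component of $\lfloor\Delta\rfloor$ is a component of $\lfloor\Delta_S\rfloor$ \cite[\S\S4.1--4.2]{Ko}.
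\item[(M2)] A dlt pair has a small projective $\Q$-factorial dlt modification \cite[\S1.4]{Ko}.
\item[(M3)] Let $(Y,\Delta)$ be projective, $\Q$-factorial and dlt, with $K_Y+\Delta$ not pseudo-effective. A finite sequence of divisorial contractions and flips leads to a $\Q$-factorial dlt pair $(Y',\Delta')$ with a Mori fibration $g\colon Y'\to B$. In particular, $\dim B<\dim Y'$ and $-(K_{Y'}+\Delta')$ is $g$-ample \cite[Corollary 1.3.3]{BCHM}, \cite[Theorem 4.1]{Bi}.
\item[(M4)] Let $Y$ be klt, and let $W\to Y$ be a projective log resolution with reduced exceptional divisor $E$. A $(K_W+E)$-minimal model program over $Y$ with ample scaling contracts all components of $E$ in finitely many steps \cite[Theorem 3.4]{Bi}. Indeed, $K_W+E$ is $\Q$-linearly equivalent over $Y$ to an effective divisor with support $E$.
\end{enumerate}

\section{Unramified cohomology and the minimal model program}

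In this section $A=\Z$ or $\Z/m$. The following theorem gives Theorem~\ref{ext} when applied to $(\bar X,D)$.

\begin{theorem}\label{dlt}
Let $(Y,\Delta)$ be a projective dlt pair of dimension $n$, with $1\le n\le4$. If $K_Y+\Delta$ is not pseudo-effective, then
\[\mathcal U(Y,\lfloor\Delta\rfloor)=H^n_\nr(\C(Y),A).\]
This group is zero if $n\le3$ or if $A=\Z$.
\end{theorem}

We argue by induction on $n$. For the rest of the section, fix $n\le4$ and assume the theorem in all smaller positive dimensions.

\subsection{Residues along negative boundary components}

\begin{lemma}\label{negative}
Let $(Y,\Delta)$ be a projective dlt pair of dimension $n$. Let $g\colon Y\to Z$ be a projective morphism such that $-(K_Y+\Delta)$ is $g$-ample. Let $S$ be a component of $\lfloor\Delta\rfloor$ with $\dim g(S)<\dim S$. Then $\partial_S$ vanishes on $\mathcal U(Y,\lfloor\Delta\rfloor)$.
\end{lemma}

\begin{proof}
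Let $u\in\mathcal U(Y,\lfloor\Delta\rfloor)$, and let $P\subset S$ be a prime divisor outside $\lfloor\Delta_S\rfloor$. By (M1), $S$ is the only component of $\lfloor\Delta\rfloor$ that contains $P$. The $P$-component of the relation $\partial\partial u=0$ in \eqref{kato} thus reads $\partial_P\partial_Su=0$. Hence $\partial_Su\in\mathcal U(S,\lfloor\Delta_S\rfloor)$.

The variety $S$ is covered by curves contracted by $g$, and $K_S+\Delta_S$ has negative degree on them. So $K_S+\Delta_S$ is not pseudo-effective. Since $1\le\dim S\le3$, the induction hypothesis gives $\mathcal U(S,\lfloor\Delta_S\rfloor)=0$.
\end{proof}

\subsection{Mori fiber spaces}

\begin{lemma}\label{mori}
Let $(Y,\Delta)$ be a projective dlt pair of dimension $n$ with a Mori fibration $g\colon Y\to B$. Then $\mathcal U(Y,\lfloor\Delta\rfloor)=\mathcal U(Y,0)$.
\end{lemma}

\begin{proof}
Let $u\in\mathcal U(Y,\lfloor\Delta\rfloor)$, and let $S$ be a component of $\lfloor\Delta\rfloor$. We must show that $\partial_Su=0$. By Lemma~\ref{negative}, we may assume that $\dim g(S)=n-1$.

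Then $S$ dominates $B$. The general fiber of $g$ is a projective line on which $\Delta$ has degree less than $2$. Consequently $S\to B$ is birational, and no other component of $\lfloor\Delta\rfloor$ dominates $B$. We have $g_*u=0$ because $\dim B<n$, so $g_*\partial u=\partial g_*u=0$. The component of $g_*\partial u$ at the generic point of $B$ is $\pm\partial_Su$.
\end{proof}

\subsection{Extension over klt singularities}

\begin{lemma}\label{klt}
If $Y$ is a projective klt variety of dimension $n$, then $\mathcal U(Y,0)=H^n_\nr(\C(Y),A)$.
\end{lemma}

\begin{proof}
Use (M4) to obtain a sequence of dlt pairs
\[(W,E)=(W_0,E_0)\dashrightarrow(W_1,E_1)\dashrightarrow\cdots\dashrightarrow(W_k,0)\]
over $Y$. The varieties $W_k$ and $Y$ are isomorphic in codimension one, so $\mathcal U(W_k,0)=\mathcal U(Y,0)$. It suffices to prove that $\mathcal U(W_i,0)=\mathcal U(W_{i+1},0)$ for each $i$.

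This is clear for a flip. A divisorial contraction $W_i\to W_{i+1}$ contracts one prime divisor $S$. Since the contraction is over $Y$, the divisor $S$ is a component of $E_i$. A class $u\in\mathcal U(W_{i+1},0)$ has no residue on $W_i$ except possibly along $S$. Lemma~\ref{negative}, applied to $(W_i,E_i)\to W_{i+1}$, gives $\partial_Su=0$. The reverse inclusion is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dlt}]
The right-hand side is contained in the left. By (M2) we may assume that $Y$ is $\Q$-factorial. Take $(Y',\Delta')$ as in (M3). Every prime divisor of $Y'$ is a divisor of $Y$, with the same coefficient in the boundary. The variety $Y'$ is klt, because $(Y',\Delta')$ is $\Q$-factorial and dlt. Lemmas~\ref{mori} and~\ref{klt} give
\[\mathcal U(Y,\lfloor\Delta\rfloor)\subset\mathcal U(Y',\lfloor\Delta'\rfloor)=\mathcal U(Y',0)=H^n_\nr(\C(Y),A).\]
A Mori fiber space is uniruled, so the last assertion follows from Theorem~\ref{ctv}.
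\end{proof}

\section{Classification by Chern classes}

We first record a consequence of mixed Hodge theory \cite{De}. If $H^k(X,\Q)=0$, then the Gysin map
\begin{equation}\label{gysin}
\bigoplus_iH^{k-2}(D_i,\Q)(-1)\longrightarrow H^k(\bar X,\Q)
\end{equation}
is surjective. Polarizable Hodge structures are semisimple, so it is also surjective on Hodge classes.

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{dlt} gives $H^4_\nr(X,\Z)=0$. By Proposition~\ref{criterion}, it remains to show that $A^3(X)=0$.

The group $A^3(X)$ is torsion. To see this, apply \eqref{gysin} with $k=6$. The rational Hodge conjecture holds for $1$-cycles on each $D_i$. Hence every $1$-cycle on $\bar X$ has a non-zero multiple homologous to a cycle supported on $D$. The two cycles are algebraically equivalent because $\Griff_1(\bar X)=0$.

The group $A^3(X)$ is also torsion-free. By Lemma~\ref{bo}(1), an element of $A^3(X)[m]$ has the form $\delta_X(u)$. By Theorem~\ref{ext}, $u$ extends to a class $\bar u\in H^4_\nr(\bar X,\Z/m)$. So $\delta_X(u)$ is the restriction of $\delta_{\bar X}(\bar u)\in\Griff_1(\bar X)=0$.
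\end{proof}

The space $X(\C)$ has the homotopy type of a complex of dimension at most $4$. Complex topological bundles on it are therefore determined by their rank, $c_1$ and $c_2$. Write $\mathrm{cl}_i\colon\CH^i(X)\to H^{2i}(X,\Z)$ for the cycle class maps.

\begin{corollary}
Let $X$ be as in Theorem~\ref{main}. A complex topological vector bundle on $X(\C)$ is algebraizable if and only if its Chern classes are algebraic. If it is algebraizable of rank $2$, then its algebraic structures, up to isomorphism, are in bijection with $\ker(\mathrm{cl}_1)\times\ker(\mathrm{cl}_2)$.
\end{corollary}

\section{The generalized Serre question}

\subsection{Chow groups of acyclic fourfolds}
The threefold analogue of the next lemma is the main result of \cite{LR}.

\begin{lemma}\label{low}
Let $X$ be an acyclic smooth affine fourfold with $\CH_0(\bar X)=\Z$. Then $\CH^i(X)=0$ for $i=1,2,4$.
\end{lemma}

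\begin{proof}
The case $i=4$ holds because $D\neq\emptyset$. Since $H^1(\bar X,\Q)=0$, the group $\CH^1(X)$ is finitely generated. For every $m$, $\CH^1(X)/m$ embeds in $H^2(X,\Z/m)=0$. So $\CH^1(X)=0$.

The group $\CH^2(X)[m]$ is a quotient of $H^3_\mot(X,\Z/m(2))$, which embeds in $H^3(X,\Z/m)=0$ by \cite{Vo}. Thus $\CH^2(X)$ is torsion-free.

Now use \eqref{gysin} with $k=4$ and the Lefschetz $(1,1)$ theorem. Every codimension $2$ cycle on $\bar X$ has a non-zero multiple homologous to a cycle on $D$. By \eqref{gysin} with $k=3$, the abelian variety $\prod\mathrm{Pic}^0(D_i)$ surjects onto the intermediate Jacobian of $H^3(\bar X)$. Since $\CH_0(\bar X)=\Z$, the Abel--Jacobi map on homologically trivial codimension $2$ cycles has torsion kernel \cite{BS}. Hence $\CH^2(X)$ is torsion, and so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{serre}(2)]
A non-trivial $\G_a$-action provides an open subset $V\times\A^1\subset X$, so $X$ is log uniruled. A smooth projective model $\bar V$ of the threefold $V$ has $\CH_0(\bar V)=\Z$. Homological and algebraic equivalence then agree on its codimension $2$ cycles \cite{BS}. Hence $\Griff_1(\bar X)=\Griff_1(\bar V)=0$. All assertions now follow from Theorem~\ref{main} and Lemma~\ref{low}.
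\end{proof}

A variety with a $\G_m$-action need not be log uniruled. For part (1) we verify the two hypotheses of Proposition~\ref{criterion} separately.

\subsection{One-cycles and torus actions}
Put $T=\G_m$. Let $\CH^*_T$ denote the equivariant Chow groups \cite{EG}, and let $x\in\CH^1_T(\mathrm{pt})$ be the class of the standard character. For any $T$-variety $U$, one has $\CH^*(U)=\CH^*_T(U)/x$.

\begin{lemma}\label{free}
Let $W$ be a smooth affine $T$-variety of dimension $n\ge2$. Let $U\subset W$ be a non-empty invariant open subset whose orbits are closed in $W$ and have finite stabilizers. Let $N$ be the least common multiple of the orders of these stabilizers.
\begin{enumerate}
\item If a prime $p$ does not divide $N$, then $\CH^{n-1}_T(U)/p=0$. Hence $\CH_1(U)/p=0$.
\item If $\CH_0(U/T)=0$, then $N\cdot\CH_1(U)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geometric quotient $Q=U/T$ is an open subset of $W/\!/T$. The map $U/\mu_N\to Q$ is a torsor under $T/\mu_N\cong\G_m$. Let $L$ be the associated line bundle.

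The finite quotient $q\colon U\to U/\mu_N$ has a transfer $q^*$ on Chow groups with $q_*q^*=N$ and $q^*q_*=\sum_{\zeta\in\mu_N}\zeta_*$ (cf.\ \cite[Example 1.7.6]{Fu}). The group $\mu_N$ acts trivially on Chow groups, since it lies in $T$. So $q^*q_*=N$ as well. As $\CH_1(U/\mu_N)$ is a quotient of $\CH_0(Q)$, this proves (2).

The same argument applies to the finite-dimensional Borel constructions that define $\CH^*_T$. Up to the sign of $c_1(L)$, we have
\[\CH^*_T(U/\mu_N)=\CH^*(Q)[x]/(Nx-c_1(L)).\]
It follows that $\CH^{n-1}_T(U)[1/N]\cong\CH_0(Q)[1/N]$. Every point of the quasi-affine variety $Q$ lies on a non-complete curve. The Picard group of a smooth affine curve is divisible, so $\CH_0(Q)$ is divisible. This proves (1).
\end{proof}

Let $Y$ be a $p$-acyclic smooth affine $T$-variety. By Smith theory, each $Y^{\mu_{p^k}}$ is $p$-acyclic, and in particular non-empty and connected. Taking $k$ large, we get the same for $F=Y^T$. Let $Y^+$ (resp.\ $Y^-$) be the closed set of points $y$ for which $ty$ has a limit as $t\to0$ (resp.\ $t\to\infty$). These are bundles of affine spaces over $F$ \cite{BB}, of ranks $r^\pm$ with $r^++r^-+\dim F=\dim Y$. In particular,
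\begin{equation}\label{cell}
\CH_{1-r^\pm}(F)\longrightarrow\CH_1(Y^\pm)\quad\text{is surjective.}
\end{equation}
Orbits outside $Y^+\cup Y^-$ are closed and have finite stabilizers.

The next result holds in every dimension. Its last step is a form of the classical localization argument showing that a cyclic group of prime order cannot act on a smooth projective variety of positive dimension with exactly one fixed point.

\begin{proposition}\label{divisible}
Let $Y$ be a $p$-acyclic smooth affine variety of dimension $n\ge2$ with a non-trivial $T$-action. Then $\CH_1(Y)/p=0$.
\end{proposition}

\begin{proof}
If $n=2$, the group embeds in $H^2(Y,\Z/p)=0$. Let $n\ge3$ and argue by induction. We may assume that the action is faithful. Then $Y_1=Y^{\mu_p}$ is a $p$-acyclic smooth affine variety of smaller dimension.

Apply Lemma~\ref{free}(1) to the complement of $Y_1\cup Y^+\cup Y^-$, if it is non-empty. It shows that $\CH_1(Y)/p$ is generated by curves in $Y_1\cup Y^+\cup Y^-$. If $Y_1\neq F$ and $\dim Y_1\ge2$, then $\CH_1(Y_1)/p=0$ by induction. Otherwise $Y_1$ is either $F$ or a smooth curve with a non-trivial action and a fixed point, so $Y_1\subset Y^+\cup Y^-$. Thus curves in $Y^+\cup Y^-$ generate.

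If one of $Y^\pm$ equals $F$, it is contained in the other. If $r^\pm\ge1$, then \eqref{cell} shows that $\CH_1(Y^\pm)$ is divisible, unless $r^\pm=1$ and $F$ is a point. After inverting the action if necessary, we are left with one case: $F=\{o\}$, $Y^+=\ell$ is an affine line, and $Y^-\cong\A^{n-1}$.

In this case $[\ell]$ generates $\CH_1(Y)/p$. Since $\CH_1(Y^-)=0$, we have $\CH_1(Y)=\CH_1(W)$ for the affine variety $W=Y\setminus Y^-$. All stabilizers on $W$ are finite, so all its orbits are closed. Let $m>0$ be the weight of $T$ on $\ell$, and let $O=\ell\setminus\{o\}$.

Suppose that $p\nmid m$. The tangent space of $Y_1$ at $o$ has only negative weights, so $Y_1\subset Y^-$. Lemma~\ref{free}(1) then applies to all of $W$, and we are done.

Suppose that $p\mid m$, so that $\ell\subset Y_1$. If $\dim Y_1\ge2$, then $[\ell]$ is zero modulo $p$ by induction. Otherwise $Y_1=\ell$, and Lemma~\ref{free}(1) applies to $W\setminus O$. The localization sequence gives
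\[x^{n-1}=c\,[O]\quad\text{in }\CH^{n-1}_T(W)/p\]
for some $c\in\Z/p$. The left side has non-zero restriction to $\CH^*_T(O)/p=(\Z/p)[x]$, so $c\ne0$. Setting $x=0$ gives $[O]=0$ in $\CH_1(W)/p$.
\end{proof}

\begin{corollary}\label{ch3}
If $X$ is as in Theorem~\ref{serre}(1), then $\CH^3(X)=0$.
\end{corollary}

\begin{proof}
The fixed locus $F$ is $p$-acyclic for all $p$, hence acyclic. We claim that $\CH_0(F)$ is cyclic. If $\dim F\le2$, then $F$ is rational; for surfaces this is \cite{GS}. If $\dim F=3$, then $X$ is an $\A^1$-bundle over $F$, and the claim follows from $\CH_0(\bar X)=\Z$. By \eqref{cell}, the curves in $X^+\cup X^-$ therefore span a finitely generated subgroup $M\subset\CH_1(X)$.

The quotient $\CH_1(X)/M$ is $\CH_1(U)$, where $U=X\setminus(X^+\cup X^-)$. If $U\ne\emptyset$, then $X$ is birational to $(U/T)\times\PP^1$. A resolution of $U/T$ is then a non-complete open subset of a smooth projective variety with $\CH_0=\Z$. Hence $\CH_0(U/T)=0$, and $\CH_1(U)$ has finite exponent by Lemma~\ref{free}(2).

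By Proposition~\ref{divisible}, $\CH_1(X)$ is divisible. It follows first that $\CH_1(U)=0$, and then that $M=0$.
\end{proof}

\subsection{Integral unramified cohomology}
Below, $F^\bullet$ denotes the Hodge filtration. If $S$ is a boundary component of a smooth variety $U$, the residue along $S$ is induced by a morphism of mixed Hodge structures $H^n(U,\Q)\to H^{n-1}(S^\circ,\Q)(-1)$, for a small enough open subset $S^\circ\subset S$ \cite{De}.

\begin{lemma}\label{hodge}
Let $Y$ be a smooth projective variety of dimension $n\le3$. If $n=3$, assume that $H^3_\nr(Y,\Q)=0$. Let $U\subset Y$ be a non-empty open subset, and let $M\subset H^n(U,\Q)$ be a mixed Hodge substructure with $F^nM=0$. Then $M$ maps to zero in $H^n(\C(Y),\Q)$.
\end{lemma}

\begin{proof}
For $n=0$ we have $M=0$. Let $n\ge1$. The residue of $M$ along a divisor $S$ is, after untwisting, a substructure of $H^{n-1}(S^\circ,\Q)$ with $F^{n-1}=0$. By induction it vanishes at the generic point of $S$. So $M$ maps to $H^n_\nr(Y,\Q)$, which settles the case $n=3$.

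For $n\le2$, the Bloch--Ogus spectral sequence shows that $H^n(Y,\Q)\to H^n_\nr(Y,\Q)$ is onto. After shrinking $U$, semisimplicity lets us lift $M$ to a Hodge substructure of $H^n(Y,\Q)$ with no component of type $(n,0)$. For $n=1$ this substructure is zero. For $n=2$ it is spanned by divisor classes, which vanish at the generic point.
\end{proof}

\begin{proposition}\label{nr}
If $X$ is as in Theorem~\ref{serre}(1), then $H^4_\nr(X,\Z)=0$.
\end{proposition}

\begin{proof}
Choose $\bar X$ equivariantly. If $T$ acts non-trivially on $D_i$, then $D_i$ is ruled. If $T$ fixes $D_i$ pointwise, then an open subset of $\bar X$ is an $\A^1$-bundle over $D_i$ \cite{BB}, so $\CH_0(D_i)=\Z$. In both cases $H^3_\nr(D_i,\Q)=0$ by Theorem~\ref{ctv}(2).

By Theorem~\ref{ctv}(1), it is enough to show that every $u\in H^4_\nr(X,\Q)$ is zero. The residues of $u$ on $X$ vanish. By the Gysin sequence, $u$ therefore comes from $M=H^4(X\setminus Z,\Q)$ for a closed subset $Z$ of codimension at least $2$.

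Removing a subset of codimension at least $3$ from $X$ does not change $H^4(X,\Q)=0$. A second Gysin sequence thus embeds $M$ in $H^1(Z^\circ,\Q)(-2)$, where $Z^\circ$ is the two-dimensional part of the smooth locus of $Z$. Hence $F^4M=0$.

By Lemma~\ref{hodge}, the residue of $M$ along each $D_i$ vanishes at the generic point. So $u\in H^4_\nr(\bar X,\Q)$, and this group is zero by Theorem~\ref{ctv}(2).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{serre}]
In case (1), Corollary~\ref{ch3} and Proposition~\ref{nr} show that Proposition~\ref{criterion} applies. The target of \eqref{chern} is zero by Lemma~\ref{low} and Corollary~\ref{ch3}, so all bundles are trivial.

A connected algebraic group acts on an affine variety through a linear quotient. If the action is non-trivial, some subgroup $\G_a$ or $\G_m$ of this quotient acts non-trivially. This gives the last assertion.
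\end{proof}

\section{Examples}

\subsection{Hypersurface complements}\label{complements}
Let $Y$ be a smooth projective fourfold with $\Griff_1(Y)=0$. Let $R\subset Y$ be any reduced divisor with affine complement $X$, and suppose that $K_Y+R$ is not pseudo-effective. Birational pushforward preserves pseudo-effectivity, so $X$ is log uniruled. Theorem~\ref{main} therefore applies to the complement of each of the following, with no restriction on singularities:
\begin{enumerate}
\item a hypersurface of degree at most $4$ in $\PP^4$;
\item an ample hypersurface of bidegree $(a,b)$ in $\PP^1\times\PP^3$ with $a=1$ \emph{or} $b\le3$;
\item an ample hypersurface of bidegree $(a,b)$ in $\PP^2\times\PP^2$ with $a\le2$ \emph{or} $b\le2$;
\item a hyperplane section of a smooth hypersurface of degree at most $4$ in $\PP^5$.
\end{enumerate}
In (4), the vanishing of $\Griff_1$ is due to Z.~Tian and R.~Zong \cite{TZ}. For comparison, the examples of bijectivity in \cite{BOS} are in rank $2$ and have $R$ smooth, of degree at most $4$ in (1), of bidegree $(1,3)$ in (2) and of bidegree $(1,2)$ in (3).

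\subsection{Logarithmic Kodaira dimension zero}
The next example uses the degree of a zero-cycle over $\C(t)$, as does Mohan Kumar's construction \cite{MK}.

\begin{proposition}\label{sharp}
The smooth affine fourfold
\[X=\{a_i^2-tb_i^2=1\ \text{ for }i=1,2,3\}\subset\G_m\times\A^6\]
is rational and has logarithmic Kodaira dimension $0$. The map $(c_1,c_2)$ on $\V_2(X)$ is neither injective nor surjective.
\end{proposition}

\begin{proof}
Adjoining $\sqrt t$ gives a finite \'etale cover $\G_m^4\to X$. Hence $X$ is smooth, of logarithmic Kodaira dimension $0$. Put $K=\C(t)$ and $L=K(\sqrt t)$. Each of the three conics has a $K$-point, so the generic fiber of $t$ is $(\PP^1_K\setminus\operatorname{Spec}L)^3$. In particular, $X$ is rational and $\CH^4(X)=0$.

Every integral subscheme of the boundary of this fiber in $(\PP^1_K)^3$ is an $L$-scheme. Zero-cycles on the boundary therefore have even degree over $K$, and coherent sheaves supported there have even Euler characteristic. By localization, we obtain homomorphisms
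\[\deg\colon\CH^3(X)\to\Z/2,\qquad\chi\colon K_0(X)\to\Z/2.\]

Let $z_i$ be the class of the divisor $Z_i=\{a_i=1,\ b_i=0\}$. We have $2z_i=0$ because $\operatorname{div}(a_i-1)=2Z_i$. We have $z_i^2=0$ because $b_i$ trivializes the conormal bundle of $Z_i$. The transverse intersection $C=Z_1\cap Z_2\cap Z_3$ is a section of $t$. Therefore $\deg(z_1z_2z_3)=1$ and $\chi([\mathcal O_C])=1$.

All Chern classes of $[\mathcal O_C]$ vanish, since $c_3=2z_1z_2z_3=0$. By the splitting theorems of \cite{Mu,AF2}, the class $2+[\mathcal O_C]$ is represented by a bundle of rank $2$. This bundle has trivial Chern classes and is not stably trivial. So $(c_1,c_2)$ is not injective.

By the splitting principle, every rank $2$ bundle satisfies $\mathrm{Sq}^2c_2=c_1c_2$ in $\CH^3(X)/2$ (cf.\ \cite{AFH}). For $(c_1,c_2)=(z_1,z_2z_3)$, the left side is $z_2^2z_3+z_2z_3^2=0$, while the right side has degree $1$. So this pair is not attained.
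\end{proof}

\subsection{Cyclic coverings}
Let $\alpha_0,\dots,\alpha_3\ge2$ be pairwise coprime, with $\alpha_0$ odd and $\alpha_3\equiv1\pmod{\alpha_1\alpha_2}$. Let $n\ge2$ be prime to $\alpha_0$. The smooth fourfold
\[Y=\{x+x^nz^{\alpha_0}+y_1^{\alpha_1}+y_2^{\alpha_2}+y_3^{\alpha_3}=0\}\subset\A^5\]
is topologically contractible. It is shown in \cite[\S6.2]{BOS} that its rank $2$ bundles are determined by their Chern classes. We can now say more.

\begin{corollary}
Every algebraic vector bundle on $Y$ is trivial.
\end{corollary}

\begin{proof}
The equation has five monomials in five variables. It is therefore homogeneous for some non-zero system of weights, and $Y$ has a non-trivial $\G_m$-action.

Let $g=\gcd(n-1,\alpha_0)$. Put $w=x^{(n-1)/g}z^{\alpha_0/g}$ and $v_i=y_i^{\alpha_i}/x$. The exponent vectors of $w,v_1,v_2,v_3$ are linearly independent modulo every prime. They are thus part of a basis of the character lattice of $\G_m^5$. In these coordinates, $Y\cap\G_m^5$ has equation $1+w^g+v_1+v_2+v_3=0$. Hence $Y$ is rational, and Theorem~\ref{serre}(1) applies.
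\end{proof}

\end{document}
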